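\documentclass[11pt]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\im}{\operatorname{Im}}

\title[Ogus's conjecture for modular motives]{Modular motives, denominators of Eichler integrals, and a conjecture of Ogus}
\author{Claude}
\date{Autonomous unpublished manuscript}

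\begin{document}
\begin{abstract}
Ogus's conjecture predicts that a de Rham class on a variety over a number field is algebraic if it is fixed by almost all crystalline Frobenii. We prove it for all tensor products of motives of newforms without complex multiplication, of arbitrary levels and weights $k\ge2$. It is enough that the class be fixed by a power of Frobenius on a set of primes of density close to one. The proof combines Frobenius tori with a lower bound for the denominators of Eichler integrals of weakly holomorphic cusp forms.
\end{abstract}

\maketitle

\section*{Introduction}
The de Rham cohomology of the motive of Ramanujan's $\Delta=\sum\tau(n)q^n$ is a plane $V$ over $\Q$. It has a basis given by $\Delta$ and by the weakly holomorphic form
\[
F=\frac{E_4^6}{\Delta}-1464E_4^3=q^{-1}-142236\,q+51123200\,q^2+\cdots .
\]
The crystalline Frobenius $\varphi_p$ acts on $V\otimes\Q_p$ with characteristic polynomial $X^2-\tau(p)X+p^{11}$. If $p$ is large and $p\nmid\tau(p)$, there is a unique $\lambda_p\in\Z_p$ for which $F+\lambda_p\Delta=\sum a(n)q^n$ is an eigenvector whose eigenvalue is a unit. The Eichler integral $\sum a(n)n^{-11}q^n$ then has coefficients in $\Z_p$ (see \cite{KS}, and \cite{GKO} for related $p$-adic constants).

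Suppose that some non-scalar endomorphism of $V$ commuted with almost all $\varphi_p$. Then the numbers $\lambda_p$ would be roots of one polynomial with rational coefficients. For forms with complex multiplication (CM) the analogous constants are indeed algebraic. For $\Delta$, such an endomorphism is forbidden by a conjecture of Ogus.

\smallskip

In general, a class in the de Rham cohomology of a smooth projective variety over a number field is called \emph{absolute Tate} if, after a Tate twist, it is fixed by almost all crystalline Frobenii \cite[\S4]{Ogus}. Classes of algebraic cycles are absolute Tate. \emph{Ogus's conjecture}, in the form given in \cite[\S7.4]{AndreM}, is the converse. It is the crystalline counterpart of the conjectures of Hodge and Tate.

Ogus showed that absolute Tate classes are Hodge classes on products of CM abelian varieties, Fermat hypersurfaces and projective spaces. For endomorphisms of the $H^1$ of an abelian variety, the conjecture follows from Bost's algebraization theorem \cite{Bost}, \cite[7.4.3]{AndreM}. It has been deduced from this for $1$-motives \cite{ABB} and for divisors on K3 surfaces \cite{CLM}. Tang \cite{Tang} combined Bost's theorem with Frobenius tori to show that absolute Tate classes are Hodge classes on several families of abelian varieties. All these results concern motives built from abelian varieties. The motive of a non-CM newform of weight $k\ge3$ is not of this kind, and to our knowledge the conjecture was open already for $V\otimes V$.

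\smallskip

We prove the conjecture for modular motives. For a newform $f$, let $H(f)$ be the de Rham realization over $\Q$ of its motive. It is a subspace of the cohomology of a Kuga--Sato variety. The results are collected in the following statement.

\begin{theorem*}
Let $f_1,\dots,f_n$ be newforms of weights $k_i\ge2$, of any levels and characters, and not necessarily distinct. Put $H=H(f_1)\otimes\cdots\otimes H(f_n)$.
\begin{enumerate}
\item If no $f_i$ has CM, then for every number field $K$, every absolute Tate class in $H\otimes K$ is the class of an algebraic cycle with rational coefficients.
\item Under the same hypothesis there is $\delta>0$ with the following property. If $s\in H\otimes\Qb$ is fixed by a power of the normalized Frobenius at all primes outside a set of upper density $<\delta$, then $s$ is a $\Qb$-linear combination of cycle classes.
\item For any newform $f$ of weight $\ge2$, a line in $H(f)\otimes\Qb$ that is not spanned by a holomorphic cusp form is moved by Frobenius at a set of primes of positive upper density.
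\end{enumerate}
\end{theorem*}

Part 1 applies, for instance, to all tensor products of motives of level one. In weight two it overlaps with the results of Tang. Part 3 takes the place of Bost's theorem, which is not available in higher weight. We deduce it from a lower bound for the denominators of Eichler integrals. For the holomorphic form $\Delta$, these denominators were discussed by Calegari, Dimitrov and Tang \cite[\S15.5]{CDT2}, and Wang, Yi and Zhang \cite{WYZ} recently proved that they grow exponentially. We need forms with poles at the cusps, and our argument is different from theirs.

Section~\ref{sec:pre} reviews Tate classes, modular motives and weakly holomorphic forms. The bound for denominators is obtained in Sections~\ref{sec:sym} and~\ref{sec:den}, and Part 3 follows in Section~\ref{sec:lines}. Parts 1 and 2 are proved in Sections~\ref{sec:tori} and~\ref{sec:tate}. Section~\ref{sec:final} lists some questions that we leave open.

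\section{Tate classes, modular motives, weakly holomorphic forms}
\label{sec:pre}
Throughout, $\Qb\subset\C$, ``almost all'' means all but finitely many, and densities are natural densities in the set of primes. We write $q=e^{2\pi iz}$ for $z$ in the upper half-plane $\Hh$, and $\theta=q\frac{d}{dq}$.

\subsection{Frobenius and Tate classes}
\label{sec:frob}
Let $Y$ be a smooth projective variety over $\Q$. For almost all $p$, crystalline cohomology provides a linear Frobenius $\varphi_p$ on $H^w_\dR(Y)\otimes\Q_p$. We extend it \emph{linearly} to $H^w_\dR(Y)\otimes\Qb_p$. By a theorem of Mazur \cite[Theorem 7.6]{Mazur}, for almost all $p$ it preserves the lattice $H^w_\dR(Y/\Z_p)$, and
\begin{equation}
\label{eqn:mazur}
\ker(\varphi_p \bmod p)=\Fil^1\bmod p .
\end{equation}

Let $K$ be a number field. For an unramified place $v\mid p$ of $K$, let $\sigma_v$ be the Frobenius automorphism of $K_v$. A class $s\in H^{w}_\dR(Y)\otimes K$, with $w$ even, is \emph{absolute Tate} if $(\varphi_p\otimes\sigma_v)s=p^{w/2}s$ for almost all $v$. This property persists when $K$ is enlarged, and it holds for classes of cycles defined over $K$ \cite[\S4]{Ogus}. We will work with a weaker condition.

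\begin{definition}
A class $s\in H^w_\dR(Y)\otimes\Qb$ is \emph{potentially Tate at $p$} if for every embedding $\iota\colon\Qb\to\Qb_p$ there is $d\ge1$ such that $\varphi_p^{2d}(\iota s)=p^{dw}\,\iota s$.
\end{definition}

Absolute Tate classes are potentially Tate at almost all $p$: take $d=[K_v:\Q_p]$. Hence so are all elements of $\Alg(Y)$, the $\Qb$-span of the classes of cycles on $Y_{\Qb}$. By a \emph{correspondence} we mean a degree-preserving map on cohomology induced by an element of $\Alg(Y\times Y')$. A correspondence maps $\Alg(Y)$ to $\Alg(Y')$, and for almost all $p$ it commutes with a power of $\varphi_p$.

\subsection{Motives of newforms}
\label{sec:mot}
Fix $N\ge5$ and $k\ge2$. Let $W$ be the Kuga--Sato variety of full level $N$ and dimension $k-1$, viewed as a smooth projective variety over $\Q$. Let $f=\sum a_nq^n$ be a newform of weight $k$, character $\chi$ and level dividing $N$. Scholl \cite{Scholl90} attaches to $f$ a motive, whose de Rham realization is a plane $V_f\subset H^{k-1}_\dR(W)\otimes\Qb$. The planes attached to the Galois conjugates of $f$ add up to $H(f)\otimes\Qb$. We use the following standard facts.

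\begin{itemize}
\item[(M1)] The plane $V_f$ is the image of an idempotent that is a $\Qb$-linear combination of correspondences defined over $\Q$. For almost all $p$, the characteristic polynomial of $\varphi_p$ on $V_f\otimes_\iota\Qb_p$ is the image under $\iota$ of $X^2-a_pX+\chi(p)p^{k-1}$. The subspace $\Fil^1V_f=\Fil^{k-1}V_f$ is a line, the \emph{Hodge line}.
\item[(M2)] If the newform $g$ is a twist of $f$ by a Dirichlet character, some correspondence induces an isomorphism $V_f\to V_g$.
\item[(M3)] The space $V_f\otimes V_f$ contains a non-zero element of $\Alg(W\times W)$.
\end{itemize}

For (M1) see \cite[Theorem 1.2.4 and \S4]{Scholl90}. The correspondence in (M2) is the classical twisting operator, cf.\ \cite{Momose}. Indeed, at a large enough level, cup product with a character of the set of geometric components of $W$ maps the $f$-isotypic part of the parabolic cohomology onto the $g$-isotypic part, and the Hecke correspondences permute transitively the copies of $V_g$ in the latter. For (M3), the idempotent in (M1) is an algebraic class in $V'\otimes V_f$, where $V'$ is the image of its transpose. The plane $V'$ is a copy of $V_{\bar f}$, and $\bar f$ is the twist of $f$ by $\chi^{-1}$, so (M2) applies.

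\subsection{Weakly holomorphic forms and Eichler integrals}
\label{sec:weak}
Put $\Gamma=\Gamma_1(N)$, and use the model over $\Q$ of its modular curve in which $\infty$ is a rational point with local parameter $q$. Let $M^!_k$ be the space of weakly holomorphic modular forms of weight $k$ on $\Gamma$. Let $S_k^!$ be the subspace of forms whose constant term vanishes at every cusp. These spaces are spanned by forms with rational Fourier coefficients. Forms with coefficients in a number field have bounded denominators, as one sees by multiplying by a power of $\Delta$ \cite[\S3.5]{Shimura}.

The parabolic de Rham cohomology of $\Gamma$ is a Frobenius-stable subspace $\DR\subset H^{k-1}_\dR(W)$, and $V_f\subset\DR\otimes\Qb$. By Scholl and Kazalicki--Scholl \cite{Scholl85,Scholl90,KS},
\[
\DR\otimes\C=S_k^!\big/\theta^{k-1}M^!_{2-k},\qquad \Fil^1\DR\otimes\C=S_k(\Gamma),
\]
compatibly with the rational structures. We fix forms $F_1,\dots,F_m\in S_k^!$ with rational coefficients whose classes are a basis of $\DR$. The congruences of \cite[\S2]{KS}, applied to a polynomial of degree one, give the following.

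\begin{itemize}
\item[(M4)] For almost all $p$ the following holds. Let $\mathfrak o$ be the ring of integers of a finite extension of $\Q_p$, and let $F=\sum a(n)q^n$ be an $\mathfrak o$-linear combination of the $F_j$. If $\varphi_p[F]=\alpha[F]$ with $\alpha\in\mathfrak o$, then
\[
\alpha\,a(n)\equiv p^{k-1}a(n/p)\pmod{p^{(k-1)e}}\qquad\text{whenever }p^e\mid n,
\]
where $a(n/p)=0$ if $p\nmid n$.
\end{itemize}

The \emph{Eichler integral} of $F=\sum a(n)q^n\in S_k^!$ is the holomorphic function
\[
\widetilde F=\sum_{n\ne0}\frac{a(n)}{n^{k-1}}\,q^n
\]
on $\Hh$. Let $\mathcal P$ be the space of polynomials in $z$ of degree $\le k-2$, with the action $|_{2-k}$ of $\SL_2(\Z)$. Bol's identity says that $\theta^{k-1}(G|_{2-k}\gamma)=(\theta^{k-1}G)|_k\gamma$. It shows that $r_F(\gamma)=\widetilde F|_{2-k}\gamma-\widetilde F$ is a cocycle on $\Gamma$ with values in $\mathcal P$. The map $F\mapsto[r_F]$ identifies $\DR\otimes\C$ with $H^1_{\rm par}(\Gamma,\mathcal P)$ \cite{KS}. By the Eichler--Shimura theorem \cite[Chapter 8]{Shimura}, every class in the latter space can be written uniquely as $[r_g]+\overline{[r_h]}$ with $g,h\in S_k(\Gamma)$.

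\section{Tate classes on modular motives}
\label{sec:main}
Parts 2 and 3 of the theorem in the introduction have the following precise form.

\begin{theorem}
\label{thm:main}
Let $f_1,\dots,f_n$ be newforms of weights $\ge2$ without CM, and let $Y$ be the product of their Kuga--Sato varieties. There is $\delta>0$ with the following property. If $s\in H(f_1)\otimes\cdots\otimes H(f_n)\otimes\Qb$ is potentially Tate at all primes outside a set of upper density $<\delta$, then $s\in\Alg(Y)$.
\end{theorem}

\begin{theorem}
\label{thm:lines}
There is $\delta(N,k)>0$ with the following property. Let $\mathcal L\subset\DR\otimes\Qb$ be a line not contained in $\Fil^1$. Then the set of primes $p$ such that $\mathcal L\otimes_\iota\Qb_p$ is not stable under $\varphi_p$, for at least one embedding $\iota\colon\Qb\to\Qb_p$, has upper density at least $\delta(N,k)$.
\end{theorem}

Both rest on a statement about power series. If $F\in S_k^!$ has coefficients in a number field, let $d_F(x)$ be the least positive integer such that $d_F(x)\,a(n)/n^{k-1}$ is an algebraic integer for all non-zero $n\le x$.

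\begin{proposition}
\label{prop:den}
For every integer $\nu\ge0$ there is $c=c(N,k,\nu)>0$ with the following property. Let $F\in S_k^!$ have coefficients in a number field, a pole of order at most $\nu$ at $\infty$, and non-zero class in $\DR\otimes\C$. Then
\[
\limsup_{x\to\infty}\frac{\log d_F(x)}{x}\ge c .
\]
\end{proposition}

We prove the proposition in two steps. First we form a combination of the functions $\widetilde F(jz)$ that is invariant under a second parabolic element, but is not modular. Then we show that such a function cannot have small denominators. The use of an additional symmetry of an Eichler integral goes back to Beukers \cite{Beukers}. The second step is an auxiliary function argument of the kind used in Andr\'e's algebraicity criterion \cite[Chapter VIII]{AndreG} and in the proof of the unbounded denominators conjecture \cite{CDT1}.

\subsection{An additional symmetry}
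\label{sec:sym}
Write $\gamma_m=\left(\begin{smallmatrix}1&0\\ m&1\end{smallmatrix}\right)$ and $L=k!\,N$. For $F\in S_k^!$ put
\begin{equation}
\label{eqn:psi}
\Psi_F(z)=\sum_{j=1}^kc_j\,\widetilde F(jz),\qquad c_j=(-1)^{j-1}\binom{k-1}{j-1}.
\end{equation}

\begin{lemma}
\label{lem:inv}
For every $F\in S_k^!$ we have $\Psi_F|_{2-k}\gamma_L=\Psi_F$.
\end{lemma}
\begin{proof}
Let $S=\left(\begin{smallmatrix}0&-1\\ 1&0\end{smallmatrix}\right)$. The function $F|_kS$ has period $N$ and no constant term. By Bol's identity, $\widetilde F|_{2-k}S$ is therefore the sum of a function of period $N$ and an element of $\mathcal P$. Write this element as $Q|_{2-k}S$ with $Q\in\mathcal P$. Since $\gamma_N=S\left(\begin{smallmatrix}1&-N\\ 0&1\end{smallmatrix}\right)S^{-1}$, the function $\widetilde F-Q$ is fixed by $\gamma_N$.

It follows that $(\widetilde F-Q)(jz)$ is fixed by $\gamma_{jN}$, and hence by $\gamma_L$ for $1\le j\le k$. Finally $\sum_jc_jQ(jz)=0$, because this sum is a difference of order $k-1$ of a polynomial in $j$ of degree at most $k-2$.
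\end{proof}

\begin{lemma}
\label{lem:orbit}
If the class of $F$ in $\DR\otimes\C$ is non-zero, then $\Psi_F$ has an infinite orbit under the action $|_{2-k}$ of $\SL_2(\Z)$.
\end{lemma}
\begin{proof}
For $\gamma\in\Gamma_1(L)$ and $1\le j\le k$, the matrix $\gamma^{(j)}=\left(\begin{smallmatrix}j&0\\0&1\end{smallmatrix}\right)\gamma\left(\begin{smallmatrix}j&0\\0&1\end{smallmatrix}\right)^{-1}$ lies in $\Gamma$. The formula
\[
(Jr)(\gamma)(z)=\sum_{j=1}^kc_j\,r(\gamma^{(j)})(jz)
\]
defines a linear map $J\colon H^1(\Gamma,\mathcal P)\to H^1(\Gamma_1(L),\mathcal P)$ that commutes with complex conjugation. The class $J[r_F]$ is represented by $\gamma\mapsto\Psi_F|_{2-k}\gamma-\Psi_F$.

For $g\in S_k(\Gamma)$ we have $J[r_g]=[r_{g^*}]$, where $g^*(z)=\sum_jc_jj^{k-1}g(jz)\in S_k(\Gamma_1(L))$. If $g\neq0$, then $g^*$ and $g$ have the same first non-zero coefficient, so $g^*\ne0$. Write $[r_F]=[r_g]+\overline{[r_h]}$ with $(g,h)\ne(0,0)$. Then $J[r_F]=[r_{g^*}]+\overline{[r_{h^*}]}$, which is non-zero by the Eichler--Shimura theorem for $\Gamma_1(L)$. Restriction to a subgroup of finite index is injective on cohomology with complex coefficients. Hence no such subgroup fixes $\Psi_F$.
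\end{proof}

Invariance under $\gamma_L$ improves Cauchy's estimate by an exponential factor. Put $y=1/(2L^2)$, and let $\|G\|$ be the maximum of a periodic function $|G|$ on the line $\im z=y$.

\begin{lemma}
\label{lem:schwarz}
Let $w,T\ge0$ be integers, and let $G=\sum_{n\ge T}b_nq^n$, with $b_T\neq0$, be holomorphic on $\Hh$. If $G|_w\gamma_L=G$, then
\[
\log|b_T|\le\log\|G\|+w-\frac{2T}{L^2}.
\]
\end{lemma}
\begin{proof}
The maximum principle for $G/q^T$ gives $|G(z)|\le\|G\|e^{-2\pi T(\im z-y)}$ when $\im z\ge y$. Consider the segment of points $z=x+iy$ with $|x+1/L|\le y$, which has length $1/L^2$. On it $Ly\le|Lz+1|\le\sqrt2Ly$, so that $\im\gamma_Lz\ge1$. Therefore, on this segment,
\[
|G(z)|=|Lz+1|^{-w}|G(\gamma_Lz)|\le(2L)^w\|G\|\,e^{-2\pi T(1-y)}.
\]
Using the bound $\|G\|$ on the rest of a period, we obtain from Jensen's inequality
\[
\log|b_T|-2\pi Ty\le\int_0^1\log|G(x+iy)|\,dx\le\log\|G\|+\frac{w\log(2L)-2\pi T(1-y)}{L^2}.
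\]
To conclude, note that $2\pi y=\pi/L^2$, that $\log(2L)\le L^2$, and that $\pi(1-2y)\ge2$.
\end{proof}

\subsection{Denominators of Eichler integrals}
\label{sec:den}
We use Siegel's lemma in the following form \cite[Chapter I, \S2]{Lang}. Let $K$ be a number field. Consider $r$ homogeneous linear equations in $n>r$ unknowns, with coefficients in $\mathcal O_K$ all of whose conjugates are at most $R\ge1$ in absolute value. Then there is a non-zero solution in $\mathcal O_K^n$ whose conjugates are at most $C_K(C_KnR)^{r/(n-r)}$ in absolute value, where $C_K$ depends only on $K$.

\begin{proof}[Proof of Proposition~\ref{prop:den}]
Let $K$ be a number field containing the coefficients of $F$. Put $t=k(\nu+1)$ and $u=12t+2-k>0$, and consider
\[
A=E_4^{3u},\qquad B=\Delta^u,\qquad Z=(\Delta^t\,\Psi_F)^{12}.
\]
These are power series in $q$ that converge on $\Hh$. By Lemma~\ref{lem:inv}, all three are fixed by $\gamma_L$ in weight $12u$. For each embedding $\sigma\colon K\to\C$ the same is true of the conjugate series $Z^\sigma$, because $F^\sigma\in S_k^!$.

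Set $\beta=\log\max(1,\|A\|,\|B\|)$, and fix a positive multiple $M$ of $4$ such that
\begin{equation}
\label{eqn:M}
\frac4M\Bigl(\frac43\beta+12u\Bigr)\le\frac1{4L^2}.
\end{equation}
The integer $M$ depends only on $N,k,\nu$. Below, $D$ is a large integer, and the implied constants may depend on $F$, $K$ and $M$ but not on $D$. Consider the $MD$ monomials
\[
G_{ij}=A^{D+M-i-j}B^iZ^j,\qquad 0\le i<D,\quad 0\le j<M .
\]
They have three properties.
\begin{itemize}
\item[(a)] They are linearly independent over $\C$. Otherwise, since $B/A$ is non-constant, $Z/A$ would be algebraic over the field of modular functions of level one. It would then have a finite orbit under $\SL_2(\Z)$, and so would $\Psi_F$, contrary to Lemma~\ref{lem:orbit}.
\item[(b)] For $n\le x$, the coefficient of $q^n$ in $d_F(x)^{12M}G_{ij}$ is an algebraic integer. Indeed, $\Delta^t\Psi_F$ is a power series whose coefficients of index at most $x$ become integral when multiplied by $d_F(x)$.
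\item[(c)] We have $\log\|G_{ij}^\sigma\|\le\beta D+O(1)$ for all $\sigma$, because $j<M$.
\end{itemize}

Let $T_0=MD/4$. We look for $x_{ij}\in\mathcal O_K$, not all zero, such that $G=\sum x_{ij}G_{ij}$ is $O(q^{T_0})$. This is a system of $T_0$ equations in $4T_0$ unknowns. By (b), its coefficients become integral when multiplied by $d_F(T_0)^{12M}$. By (c) and Cauchy's estimate on the line $\im z=y$, the conjugates of the original coefficients are at most $\exp(\beta D+\pi T_0/L^2+O(1))$ in absolute value. Siegel's lemma therefore gives a solution with
\[
\log\max_{i,j,\sigma}|x_{ij}^\sigma|\le\frac13\Bigl(12M\log d_F(T_0)+\beta D+\frac{\pi T_0}{L^2}\Bigr)+O(\log D).
\]
By (a), $G\neq0$. Write $G=bq^T+\cdots$ with $b\ne0$ and $T\ge T_0$. Using (c) again, we get for every $\sigma$
\[
\log\|G^\sigma\|\le4M\log d_F(T)+\frac43\beta D+\frac{\pi T}{3L^2}+O(\log D).
\]

By (b), $d_F(T)^{12M}b$ is a non-zero algebraic integer. Hence $\log|b^\sigma|\ge-12M\log d_F(T)$ for some $\sigma$. The function $G^\sigma$ is fixed by $\gamma_L$ in weight $12u(D+M)$, so Lemma~\ref{lem:schwarz} yields
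\[
16M\log d_F(T)\ge\Bigl(2-\frac\pi3\Bigr)\frac T{L^2}-\Bigl(\frac43\beta+12u\Bigr)D-O(\log D).
\]
Now $D\le4T/M$ and $2-\pi/3-1/4>2/3$. By \eqref{eqn:M}, the right-hand side is thus at least $2T/(3L^2)$ when $D$ is large. Since $T\to\infty$ with $D$, the proposition holds with $c=1/(24ML^2)$.
\end{proof}

\subsection{Lines stable under Frobenius}
\label{sec:lines}
\begin{proof}[Proof of Theorem~\ref{thm:lines}]
Let $\nu$ bound the orders of the poles of $F_1,\dots,F_m$ at $\infty$. The line $\mathcal L$ is spanned by the class of a form $F=\sum a(n)q^n$ that is a combination of the $F_j$ with algebraic integer coefficients. Let $\Sigma$ be the set of primes described in the theorem.

Since $[F]\notin\Fil^1$, for almost all $p$ and every $\iota$ the class $\iota[F]$ is integral and its reduction lies outside $\Fil^1$. Take such a prime $p\notin\Sigma$, large enough for \eqref{eqn:mazur} and (M4) to hold and for the $F_j$ to be $p$-integral. Then $\varphi_p(\iota[F])=\alpha\,\iota[F]$, and $\alpha$ is a unit by \eqref{eqn:mazur}. By (M4) and induction on $e$, the number $\iota a(n)$ is divisible by $p^{(k-1)e}$ whenever $p^e\mid n$. So the coefficients of $\widetilde F$ are integral at all places above $p$.

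The coefficients of $F$ have bounded denominators, and the power of a prime dividing a positive integer $n\le x$ is at most $x$. It follows that
\[
\log d_F(x)\le(k-1)\,\#\{p\in\Sigma:p\le x\}\,\log x+O(1).
\]
By Proposition~\ref{prop:den} and the prime number theorem, $\Sigma$ has upper density at least $\delta(N,k):=c(N,k,\nu)/(k-1)$.
\end{proof}

\subsection{Frobenius tori}
\label{sec:tori}
The next lemma is an instance of Serre's theory of Frobenius tori \cite{SerreR}, which Tang \cite{Tang} applied to absolute Tate classes. We include the proof.

\begin{lemma}
\label{lem:tori}
Let $g_1,\dots,g_r$ be newforms without CM, of weights $k_i\ge2$ and characters $\chi_i$, no two of which are twists of each other. Let $\xi_i(p)$ be the ratio, in either order, of the roots of $X^2-a_p(g_i)X+\chi_i(p)p^{k_i-1}$. Then $\xi_1(p),\dots,\xi_r(p)$ are multiplicatively independent for all $p$ in a set of density one.
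\end{lemma}
\begin{proof}
We first reduce to finitely many relations. The $\xi_i(p)$ lie in a number field $E_p$ whose degree is bounded independently of $p$. They are units away from $p$, and by Deligne's bound all their conjugates have absolute value one. For a prime $\mathfrak P\mid p$ of $E_p$ we have $|\ord_{\mathfrak P}\xi_i(p)|\le(k_i-1)[E_p:\Q]$. Hence the integer matrix $(\ord_{\mathfrak P}\xi_i(p))_{\mathfrak P,i}$ takes finitely many values as $p$ varies.

If the $\xi_i(p)$ are dependent, this matrix kills a non-zero vector $(m_i)\in\Z^r$, which can be chosen from a finite set independent of $p$. By Kronecker's theorem, $\prod\xi_i(p)^{m_i}$ is then a root of unity, and its order is bounded. It is therefore enough to show, for each fixed non-zero $(m_i)$, that the primes with $\prod\xi_i(p)^{\pm m_i}=1$ for some choice of signs have density zero.

Fix a prime $\ell$ and an embedding $\Qb\to\Qb_\ell$. Let $\rho_i$ be the Galois representation of $g_i$, and let $\mathcal G\subset\PGL_2(\Qb_\ell)^r$ be the image of the product of their projectivizations. Since $g_i$ has no CM, the projection of $\mathcal G$ to each factor is Zariski dense \cite[\S4]{Ribet}. Suppose that $\mathcal G$ is not Zariski dense. The group $\PGL_2$ is simple and its automorphisms are inner, so Goursat's lemma gives $i\ne j$ and a character $\varepsilon$ with $\rho_i\simeq\rho_j\otimes\varepsilon$. Comparing the Hodge--Tate weights of the adjoint representations gives $k_i=k_j$. Comparing determinants then shows that $\varepsilon$ has finite order. Thus $g_i$ is a twist of $g_j$, contrary to the hypothesis.

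So $\mathcal G$ is Zariski dense in the connected group $\PGL_2^r$, and so is each of its open subgroups. If $\xi(h)$ denotes the ratio of the eigenvalues of $h\in\PGL_2$, then
\[
(h_1,\dots,h_r)\longmapsto\prod_{\epsilon\in\{\pm1\}^r}\Bigl(\prod_{i=1}^r\xi(h_i)^{\epsilon_im_i}-1\Bigr)
\]
is a non-zero regular class function on $\PGL_2^r$. Its zeros in the compact $\ell$-adic Lie group $\mathcal G$ form a closed analytic subset with empty interior, which has Haar measure zero. Chebotarev's density theorem completes the proof (cf.\ \cite{SerreC}).
\end{proof}

\subsection{Algebraicity of Tate classes}
\label{sec:tate}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\delta\le1$ be the least of the constants that Theorem~\ref{thm:lines} gives for the levels and weights of $f_1,\dots,f_n$.

The space containing $s$ is a direct sum of tensor products of planes attached to Galois conjugates of the $f_i$. By (M1) the projections commute with Frobenius, so we may treat each component of $s$ separately. Among the newforms occurring in one component, choose representatives $g_1,\dots,g_r$ of the classes up to twist, and put $V_i=V_{g_i}$. By (M2), the summand is the isomorphic image, under a correspondence, of a space
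\[
\mathbb V=V_1^{\otimes n_1}\otimes\cdots\otimes V_r^{\otimes n_r}.
\]
This correspondence commutes with a power of $\varphi_p$ for almost all $p$, and it preserves algebraic classes. We may therefore assume that $s\in\mathbb V$.

\smallskip

We claim that $s$ is invariant under $\prod_i\SL(V_i)$. Let $\mathcal S$ be the set of primes at which $s$ is potentially Tate and at which (M1) and the conclusion of Lemma~\ref{lem:tori} hold. The complement of $\mathcal S$ has upper density $<\delta$; in particular $\mathcal S$ is not empty. For $p\in\mathcal S$ and an embedding $\iota$, put
\[
u_i=\frac{\varphi_p^2}{\det(\varphi_p|V_i)}\in\SL(V_i\otimes_\iota\Qb_p).
\]
The eigenvalues of $u_i$ are $\iota\xi_i(p)^{\pm1}$. They are distinct, so $u_i$ lies in a unique maximal torus $\mathbb T_i$. The determinant of $\varphi_p$ on $V_i$ is $p^{k_i-1}$ times a root of unity, so a positive power of $(u_1,\dots,u_r)$ fixes $\iota s$. By multiplicative independence, this power generates a Zariski dense subgroup of $\mathbb T_1\times\cdots\times\mathbb T_r$. Hence every $\mathbb T_i$ fixes $\iota s$.

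Let $\mathfrak g_i\subset\mathfrak{sl}(V_i)$ be the annihilator of $s$. It is defined over $\Qb$ and does not depend on $p$ or $\iota$. The Lie algebra $\mathfrak g_i\otimes_\iota\Qb_p$ contains $\operatorname{Lie}\mathbb T_i$. If it is larger, it contains a root vector. Then $\iota s$ is either zero or a highest weight vector of weight zero, and so $\mathfrak g_i=\mathfrak{sl}(V_i)$.

Suppose now that $\mathfrak g_i\ne\mathfrak{sl}(V_i)$ for some $i$. Then $\mathfrak g_i\otimes_\iota\Qb_p=\operatorname{Lie}\mathbb T_i$ for all $p\in\mathcal S$ and all $\iota$. A generator of $\mathfrak g_i$ thus has two eigenlines in $V_i$, and under $\iota$ they become the eigenlines of $u_i$. Since $\varphi_p$ commutes with $u_i$, it preserves both lines, for all $p\in\mathcal S$ and all $\iota$. At least one of the two is not the Hodge line. This contradicts Theorem~\ref{thm:lines}, and the claim follows.

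\smallskip

The claim applies in particular to the non-zero algebraic class in $V_i\otimes V_i$ given by (M3). That class therefore spans the line $\bigwedge^2V_i$ of invariants. By the first fundamental theorem of invariant theory for $\SL_2$, the invariants of $\prod_i\SL(V_i)$ in $\mathbb V$ are spanned by tensor products of these classes, with the factors permuted. Up to sign, such permutations are induced by permutations of the Kuga--Sato varieties. Hence $s$ lies in the span of the algebraic classes.
\end{proof}

It remains to deduce Part 1 of the theorem in the introduction. Let $s\in H\otimes K$ be absolute Tate. By Theorem~\ref{thm:main} we can write $s=\sum\lambda_j[C_j]$, where $\lambda_j\in\Qb$ and the $C_j$ are cycles with linearly independent classes. Enlarge $K$ to a Galois extension of $\Q$ that contains the $\lambda_j$ and over which the $C_j$ are defined. Since $s$ and the $[C_j]$ are absolute Tate, we get $\sigma_v(\lambda_j)=\lambda_j$ for almost all $v$. By Chebotarev's theorem $\lambda_j\in\Q$, so $s$ is the class of a cycle with rational coefficients. \qed

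\subsection{Final remarks}
\label{sec:final}
\begin{enumerate}
\item Theorem~\ref{thm:lines} holds for CM forms, but we have not treated them in Theorem~\ref{thm:main}. Tensor products of CM motives of different weights carry further Tate classes, coming from relations between Hecke characters. The correspondences in (M2) and (M3) do not account for these.
\item We do not show that the Hodge line of a non-CM form is moved by infinitely many $\varphi_p$. At an ordinary prime, its stability amounts to the splitting of the local Galois representation, and it does not make any Eichler integral integral. The proof avoids this question because the stabilizer of a vector in $\mathbb V$ that is fixed by a maximal torus is reductive.
\item The constant $\delta(N,k)$ is effective but very small. For a CM form, both eigenlines of the complex multiplication are stable at the split primes, so Theorem~\ref{thm:lines} cannot hold in general with a constant larger than $1/2$. It would be interesting to know whether, for a non-CM form, a given line in $V_f$ can be stable at a set of primes of positive density.
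\end{enumerate}

\end{document}
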